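\documentclass[12pt,reqno]{amsart}

\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[text={425pt,650pt},centering]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{\bf{Remark}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\sn}{\mathsf{s}}

\begin{document}

\title[Optimal rates of convergence]
{Optimal rates of convergence for periodic homogenization of multiscale convex Hamilton--Jacobi equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the optimal rate of convergence in the homogenization of $u^\ep_t+H(x,x/\ep,Du^\ep)=0$ for convex, coercive Hamiltonians and Lipschitz initial data. In one dimension the rate is $\mathcal{O}(\ep)$ whenever $H$ is Lipschitz in the slow variable, with no structural assumption. In dimension $n\geq 2$ it is $\mathcal{O}(\ep^{\beta/(1+\beta)})$ when the Lagrangian is of class $\mathrm{C}^\beta$ in the slow variable, $0<\beta\leq 2$. For smooth, uniformly convex Hamiltonians this improves the known rate $\mathcal{O}(\ep^{1/2})$ to $\mathcal{O}(\ep^{2/3})$. Explicit examples attain each of these exponents, and $2/3$ cannot be improved even for real-analytic Hamiltonians. The proof uses optimal control and a rearrangement of translated copies of a nearly minimizing path.
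\end{abstract}

\maketitle

\section{Introduction}

We begin by recalling the homogenization problem; see \cite{Bardi,Tran} for background on viscosity solutions. Let $\T^n=\R^n/\Z^n$, let $H=H(x,y,p)$ be a Hamiltonian on $\R^n\times\T^n\times\R^n$, and let $u_0\in\mathrm{Lip}(\R^n)$. For $\ep\in(0,1)$ we denote by $u^\ep$ the Lipschitz viscosity solution of
\begin{equation}\label{Ce}
\begin{cases}
u^\ep_t+H\left(x,\frac{x}{\ep},Du^\ep\right)=0 &\text{in }\R^n\times(0,\infty),\\
u^\ep(x,0)=u_0(x) &\text{on }\R^n.
\end{cases}\tag{C$_\ep$}
\end{equation}
We call $x$ the slow variable and $y$ the fast variable. The standing assumptions are the following.
\begin{itemize}
\item[(H1)] $H$ is bounded and uniformly continuous on $\R^n\times\T^n\times B(0,R)$ for each $R>0$.
\item[(H2)] $\inf_{x,y}H(x,y,p)\to+\infty$ as $|p|\to\infty$.
\item[(H3)] $p\mapsto H(x,y,p)$ is convex for each $(x,y)$.
\end{itemize}
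For each $(x,p)$ there is exactly one number $\overline{H}(x,p)$ for which the cell problem
\begin{equation}
H\big(x,y,p+D_yv(y)\big)=\overline{H}(x,p)\qquad\text{in }\T^n \tag{CP}
\end{equation}
has a continuous viscosity solution. By the work of Lions, Papanicolaou and Varadhan \cite{LPV} and Evans \cite{Evans}, $u^\ep$ converges locally uniformly to the solution $u$ of
\begin{equation}
\begin{cases}
u_t+\overline{H}(x,Du)=0 &\text{in }\R^n\times(0,\infty),\\
u(x,0)=u_0(x) &\text{on }\R^n.
\end{cases}\tag{C}
\end{equation}
Since information travels at finite speed, the boundedness of $u_0$, which is often assumed, plays no role here.

The first rate, $\mathcal{O}(\ep^{1/3})$, is due to Capuzzo-Dolcetta and Ishii \cite{CDI} and does not need convexity. When $H=H(y,p)$ is convex, the optimal rate is $\mathcal{O}(\ep)$. Mitake, Tran and Yu \cite{MTY} proved this for $n=1$ and in several other cases, and Cooperman \cite{Coop1} came within a logarithm in every dimension. Tran and Yu \cite{TY} settled the question using a curve cutting lemma of Burago \cite{Burago}. Without convexity the rate $\mathcal{O}(\ep)$ fails \cite{Coop2}. Related results for time-periodic, viscous and obstacle problems can be found in \cite{Nguyen,LTY,SY} and the references there.

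Less is known when a convex Hamiltonian also depends on the slow variable. The two closest results are these.
\begin{itemize}
\item Tu \cite{Tu} obtained the rate $\mathcal{O}(\ep)$ on compact sets for $n=1$ and $H=H(p)+V(x,y)$, with $H(p)$ strictly convex and $\mathrm{C}^2$, under five further conditions (A0)--(A4). One of them requires $V(x,\cdot)$ to attain the same maximum, at the same point, for all $x$. The result covers $H=\frac12|p|^2+a(x)b(y)$ with $a>0$ and $\max b=0$.
\item Han and Jang \cite{HJ} proved, for every $n$ and every convex $H$ that is Lipschitz in $x$, that
\begin{equation}\label{HJrate}
|u^\ep(x,t)-u(x,t)|\leq C\big(\ep+t\sqrt{\ep}\,\big).
\end{equation}
See \cite{DEHZ} for an extension to the Wasserstein space.
\end{itemize}
The examples of \cite{HJ} show that \eqref{HJrate} is sharp for short times. To our knowledge, the optimal exponent at a fixed time $t>0$ has not been determined, and \eqref{HJrate} has remained the best general bound even for $n=1$ and even for smooth $H$. In this paper we find the optimal exponent in every dimension.

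\subsection{Main results}

In one dimension, all the structural conditions of \cite{Tu} can be removed.

\begin{thm}\label{thm1}
Let $n=1$ and $0<\beta\leq1$. Assume $\mathrm{(H1)}$--$\mathrm{(H3)}$, and assume that for each $R>0$ there is $K_R$ such that
\begin{equation}\label{holder}
|H(x,y,p)-H(x',y,p)|\leq K_R|x-x'|^\beta\qquad\text{for all }x,x',y\text{ and }|p|\leq R.
\end{equation}
Then, for all $x\in\R$, $t\geq0$ and $\ep\in(0,1)$,
\begin{equation*}
|u^\ep(x,t)-u(x,t)|\leq C\big(\ep+t\ep^\beta\big),
\end{equation*}
where $C$ depends only on $H$, $\beta$ and $\mathrm{Lip}(u_0)$. In particular, the error is at most $C(1+t)\ep$ when $H$ is Lipschitz in $x$.
\end{thm}

In higher dimensions the rate is governed by the regularity of the Lagrangian in $x$. Only bounded momenta matter, so we set
\begin{equation*}
L_R(x,y,v)=\max_{|p|\leq R}\big\{p\cdot v-H(x,y,p)\big\}.
\end{equation*}
For $0<\beta\leq2$ we consider the following one-sided $\mathrm{C}^\beta$ condition.
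\begin{itemize}
\item[(R$_\beta$)] For each $R>0$ there is $K_R$ with the following property. For every $(x,y,v)$ there is $g\in\R^n$ with $|g|\leq K_R$ and
\begin{equation*}
L_R(x+h,y,v)\leq L_R(x,y,v)+g\cdot h+K_R|h|^\beta\qquad\text{for all }h\in\R^n.
\end{equation*}
\end{itemize}

\begin{thm}\label{thm2}
Let $n\geq1$ and $0<\beta\leq2$. Assume $\mathrm{(H1)}$--$\mathrm{(H3)}$ and $\mathrm{(R_\beta)}$. Then, for all $x\in\R^n$, $t\geq0$ and $\ep\in(0,1)$,
\begin{equation}\label{rate2}
|u^\ep(x,t)-u(x,t)|\leq C\Big(\ep+(t\ep)^{2/3}+t\ep^{\frac{\beta}{1+\beta}}\Big)\leq 3C(1+t)\,\ep^{\frac{\beta}{1+\beta}},
\end{equation}
where $C$ depends only on $n$, $H$, $\beta$ and $\mathrm{Lip}(u_0)$.
\end{thm}

Condition (R$_\beta$) is easy to check in terms of $H$.

\begin{cor}\label{cor}
Assume $\mathrm{(H1)}$--$\mathrm{(H3)}$. Then $\mathrm{(R_\beta)}$, and hence \eqref{rate2}, holds in each of the following cases.
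\begin{itemize}
\item[(a)] $0<\beta\leq1$ and \eqref{holder} holds.
\item[(b)] $1<\beta\leq2$ and $H=H_0(y,p)+V(x,y)$, where $D_xV$ is bounded and $(\beta-1)$-H\"older in $x$, uniformly in $y$.
\item[(c)] $1<\beta\leq2$ and, uniformly on each set $\R^n\times\T^n\times B(0,R)$, $H$ is strongly convex in $p$, while $D_xH$ is bounded, $(\beta-1)$-H\"older in $x$ and Lipschitz in $p$.
\end{itemize}
With $\beta=2$, cases $\mathrm{(b)}$ and $\mathrm{(c)}$ give the rate $\mathcal{O}(\ep^{2/3})$.
\end{cor}

For $n\geq2$ these exponents cannot be improved.

\begin{thm}\label{thm3}
In each of the following cases there are $c,C>0$ such that
\begin{equation*}
u^\ep(0,t)-u(0,t)\geq c\,t\,\ep^{\kappa}-C\ep\qquad\text{for all }t>0,\ \ep\in(0,1).
\end{equation*}
\begin{itemize}
\item[(i)] $n\geq2$, $0<\beta\leq2$, $\kappa=\frac{\beta}{1+\beta}$, $u_0=0$ and
\begin{equation*}
H=\tfrac12|p|^2+p_1\cos(2\pi y_2)-\tfrac12\sin^2(2\pi y_2)-|\tanh x_1|^\beta.
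\end{equation*}
\item[(ii)] $n\geq3$, $\kappa=\frac23$, $u_0$ is a suitable linear function and $H=\frac12|p|^2+a(x)b(y)$ for suitable smooth $a,b$, where $a\geq1$ is bounded with all its derivatives and $\max b=0$.
\item[(iii)] $n\geq2$, $\kappa=\frac12$, $u_0=0$ and
\begin{equation*}
H=\tfrac12\sum_{j\neq2}p_j^2+G(p_2)+p_1\cos(2\pi y_2)-\tfrac12\sin^2(2\pi y_2)+p_2\tanh x_1,
\end{equation*}
where $G\in\mathrm{C}^\infty(\R)$ is convex and superlinear and vanishes on $[-1,1]$.
\end{itemize}
\end{thm}

\begin{rem}
The Hamiltonian in (i) satisfies (R$_\beta$) by Corollary \ref{cor}. Hence \eqref{rate2} is optimal in both $\ep$ and $t$ for $t\geq1$ and small $\ep$. The case $\beta=1$ shows that \eqref{HJrate} is sharp at fixed times when $n\geq2$. For $\beta=2$ the Hamiltonian is real-analytic, so more regularity does not give a better rate than $\ep^{2/3}$. Example (ii) shows that the theorem of \cite{Tu} on separable potentials does not extend to $n\geq3$; on a bounded time interval, $u_0$ may be truncated to make it bounded. Example (iii) shows that smoothness and convexity of $H$ alone do not improve on $\sqrt\ep$, which is why (R$_\beta$) is imposed on the Lagrangian. Theorem \ref{thm1} is optimal as well; see Remark \ref{rem1d}.
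\end{rem}

\begin{rem}
Theorem \ref{thm1} can be localized. Suppose that $H$ is continuous, bounded for bounded $p$, and satisfies (H2) and (H3). Suppose also that \eqref{holder} holds for $x,x'$ in each compact interval. Replace $H(x,y,p)$ by $H(\Pi(x),y,p)$, where $\Pi$ is the projection onto a large interval. By finite speed of propagation, this changes neither $u^\ep$ nor $u$ on $[-R,R]\times[0,T]$. The error on that set is therefore at most $C(R,T)\ep^\beta$. Condition (A3) of \cite{Tu} makes $V_x$ locally bounded, so this contains the main theorem of that paper.
\end{rem}

\begin{rem}
Since $(t\ep)^{2/3}\leq\ep+t\sqrt\ep$, the bound \eqref{rate2} reduces to \eqref{HJrate} for $\beta=1$ and is never worse for $\beta>1$. We do not know whether the middle term of \eqref{rate2}, which matters only for $\beta>1$ and $t<1$, can be dropped. We also do not determine the best rate within the subclass of smooth Hamiltonians $\frac12|p|^2+V(x,y)$ in dimension two.
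\end{rem}

We now describe the method. Following Burago \cite{Burago} and Tran and Yu \cite{TY}, we compare the scales $\ep$ and $\ep/2$ by cutting and reassembling paths. Han and Jang \cite{HJ} freeze the slow variable on time intervals of length $r$. This costs $r+\ep/r$ per unit time and leads to $\sqrt\ep$. In one dimension we show that the cuts can be made free of charge, which allows freezing at the spatial scale $\ep$.

In higher dimensions we instead cancel the first-order part of the freezing error. We take all translates of a path by vectors in a symmetric cube of size $r$, cut them into short edges, and link the edges in a new order. Each edge is used exactly once, so the first-order terms sum to zero. Costly links occur only near the boundary of the cube. The new paths have the right endpoints only on average, and we correct this by a splicing argument based on a theorem of Stromquist and Woodall \cite{SW}. The examples are inspired by Hedlund's metric with disjoint fast lanes \cite{Hedlund} and by chattering in optimal control \cite{ZB}.

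\subsection{Organization of the paper}
Section 2 sets up the control problem and proves Theorem \ref{thm1}. Section 3 contains the proofs of Theorem \ref{thm2} and Corollary \ref{cor}. Theorem \ref{thm3} is proved in Section 4. Two auxiliary lemmas are proved in the Appendix.

\section{One-dimensional setting}

\subsection{Setting and simplifications}

This subsection applies in every dimension. We assume (H1)--(H3) and (R$_\beta$). Note that \eqref{holder} gives (R$_\beta$) with $g=0$. We write $\alpha=\min\{\beta,1\}$, and $C$ denotes constants that depend only on $n$, $H$, $\beta$ and $\mathrm{Lip}(u_0)$.

There is $R_0$, independent of $\ep$, such that $\|Du^\ep\|_{L^\infty}<R_0$ (see \cite{Tran}). Put $L=L_{R_0}$, and let $M>0$ be any Lipschitz constant for the functions $H(x,y,\cdot)$ on $B(0,R_0+1)$. Then
\begin{equation*}
H(x,y,p)=\max_{|v|\leq M}\big\{p\cdot v-L(x,y,v)\big\}\qquad\text{for }|p|\leq R_0.
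\end{equation*}
Indeed, $\geq$ follows from the definition of $L$, and equality is attained at any $v\in\partial_pH(x,y,p)$. Thus $u^\ep$ solves the Bellman equation of a control problem with compact control set and bounded, uniformly continuous running cost. By \cite[Chapter III]{Bardi},
\begin{equation}\label{control}
u^\ep(x,t)=\inf\left\{u_0(\gamma(0))+\int_0^tL\Big(\gamma,\frac{\gamma}{\ep},\dot\gamma\Big)ds\;:\;\gamma(t)=x,\ |\dot\gamma|\leq M\right\}.
\end{equation}
Moreover, for every $M$-Lipschitz curve $\gamma$ and $0\leq s_1<s_2$,
\begin{equation}\label{dpp}
u^\ep(\gamma(s_2),s_2)-u^\ep(\gamma(s_1),s_1)\leq\int_{s_1}^{s_2}L\Big(\gamma,\frac\gamma\ep,\dot\gamma\Big)ds.
\end{equation}
Condition (R$_\beta$) and the boundedness of $L$ for $|v|\leq M$ give
\begin{equation}\label{Lholder}
|L(x,y,v)-L(x',y,v)|\leq C|x-x'|^\alpha\qquad\text{for }|v|\leq M.
\end{equation}

It is convenient to let the fast variable jump. A \emph{broken $\ep$-path} on an interval is a pair $(\xi,y)$, where $\xi$ is an $M$-Lipschitz curve in $\R^n$, $y$ takes values in $\T^n$, and $y-\xi/\ep$ is a $\T^n$-valued step function. We call $y$ the \emph{phase} and its jumps the \emph{breaks}. The next lemma, proved in the Appendix, says that each break costs $\mathcal{O}(\ep)$.

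\begin{lem}\label{broken}
If $(\xi,y)$ is a broken $\ep$-path on $[0,t]$ with at most $J$ breaks, then
\begin{equation*}
u^\ep(\xi(t),t)\leq u_0(\xi(0))+\int_0^tL(\xi,y,\dot\xi)\,ds+C(J+1)\ep+Ct\ep^\alpha.
\end{equation*}
\end{lem}

Finally, since $u^\ep\to u$ pointwise,
\begin{equation}\label{telescope}
|u^\ep-u|\leq\sum_{j\geq0}\big|u^{2^{-j}\ep}-u^{2^{-j-1}\ep}\big|.
\end{equation}
It therefore suffices to bound $u^\ep-u^{\ep'}$ from above when $\ep'/\ep\in\{\frac12,2\}$.

\subsection{Proof of Theorem \ref{thm1}}

Let $n=1$, so that $\alpha=\beta$ under the hypotheses of the theorem. A \emph{loop} of period $T$ and degree $d\in\Z$ is an $M$-Lipschitz function $\eta:[0,T]\to\R$ with $\eta(T)-\eta(0)=d$. We extend it to $\R$ by $\eta(s+T)=\eta(s)+d$. For a frozen point $z\in\R$, its action is
\begin{equation*}
A_z[\eta]=\int_0^TL(z,\eta,\dot\eta)\,ds.
\end{equation*}
We use three operations on loops.
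\begin{itemize}
\item \emph{Doubling.} The restriction of $\eta$ to $[0,2T]$ is a loop of degree $2d$ and action $2A_z[\eta]$.
\item \emph{Halving.} Let $d=\pm2$ and $F(s)=\eta(s+T/2)-\eta(s)$. Since $F(0)+F(T/2)=d$, there is $s_*\in[0,T/2]$ with $F(s_*)=d/2$. The restrictions of $\eta$ to $[s_*,s_*+T/2]$ and $[s_*+T/2,s_*+T]$ are then loops of degree $d/2$. Their actions add up to $A_z[\eta]$, so one of them has action at most $A_z[\eta]/2$.
\item \emph{Restarting.} If $d\neq0$, then $\eta$ takes every real value. By shifting the parameter we can prescribe $\eta(0)$ without changing the period, the degree or the action.
\end{itemize}
Each operation increases the oscillation of the loop over its period by at most $|d|$.

\begin{prop}\label{prop1d}
If $\ep,\ep'\in(0,1)$ and $\ep'/\ep\in\{\frac12,2\}$, then
\begin{equation*}
u^\ep(x,t)\leq u^{\ep'}(x,t)+C(\ep+t\ep^\beta).
\end{equation*}
\end{prop}

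\begin{proof}
Let $\gamma$ be admissible in \eqref{control} and put $\delta=\max\{\ep,\ep'\}$. Set $s_0=0$, and let $s_{k+1}$ be the first time after $s_k$ at which $|\gamma-\gamma(s_k)|=\delta$. This defines finitely many times $s_0<\dots<s_N\leq t$. Write $x_k=\gamma(s_k)$ and $s_{N+1}=t$. Then $|\gamma-x_k|\leq\delta$ on $[s_k,s_{k+1}]$ for $0\leq k\leq N$. Define
\begin{equation*}
\eta_k(s)=\gamma(s_k+\ep's)/\ep',\qquad 0\leq s\leq(s_{k+1}-s_k)/\ep'.
\end{equation*}
The oscillation of $\eta_k$ is at most $4$.

For $k<N$, $\eta_k$ is a loop of degree $(x_{k+1}-x_k)/\ep'$. If $\ep'=2\ep$, this degree is $\pm1$ and we double the loop. If $\ep'=\ep/2$, it is $\pm2$ and we halve the loop, with $z=x_k$. In both cases we then restart it at $x_k/\ep$. The result is a loop $\tilde\eta_k$ of period $(s_{k+1}-s_k)/\ep$ and degree $(x_{k+1}-x_k)/\ep$. Its oscillation is bounded by an absolute constant, and $\ep A_{x_k}[\tilde\eta_k]\leq\ep'A_{x_k}[\eta_k]$. On $[s_k,s_{k+1}]$ put
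\begin{equation*}
\xi(s)=\ep\tilde\eta_k\big((s-s_k)/\ep\big),\qquad y(s)=\xi(s)/\ep.
\end{equation*}
Then $\xi$ joins $x_k$ to $x_{k+1}$, and
\begin{equation}\label{piece}
|\xi-x_k|\leq C\ep,\qquad\int_{s_k}^{s_{k+1}}L(x_k,y,\dot\xi)\,ds\leq\int_{s_k}^{s_{k+1}}L\Big(x_k,\frac{\gamma}{\ep'},\dot\gamma\Big)ds.
\end{equation}

The last piece $\eta_N$ need not be a loop. If $\ep'=2\ep$, let $\tilde\eta_N$ run through $\eta_N$ twice, jumping back to its starting point in between. If $\ep'=\ep/2$, let $\tilde\eta_N$ be the half of $\eta_N$, in time, with the smaller action at $z=x_N$. On $[s_N,t]$ put $y(s)=\tilde\eta_N((s-s_N)/\ep)$. Let $\xi$ be the Lipschitz curve with $\xi(s_N)=x_N$ and $\dot\xi=\ep\dot y$ almost everywhere. Then \eqref{piece} also holds for $k=N$.

We have built a broken $\ep$-path on $[0,t]$ with at most two breaks, $\xi(0)=\gamma(0)$ and $|\xi(t)-x|\leq C\ep$. By \eqref{Lholder} and \eqref{piece},
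\begin{equation*}
\int_0^tL(\xi,y,\dot\xi)\,ds\leq\int_0^tL\Big(\gamma,\frac\gamma{\ep'},\dot\gamma\Big)ds+Ct\ep^\beta.
\end{equation*}
Apply Lemma \ref{broken} and the Lipschitz bound on $u^\ep$, and take the infimum over $\gamma$.
\end{proof}

Theorem \ref{thm1} follows from Proposition \ref{prop1d} and \eqref{telescope} by summing two geometric series.

\section{General multidimensional setting}

Theorem \ref{thm2} is a consequence of the following comparison.

\begin{prop}\label{propnd}
Let $\ep,\ep'\in(0,1)$ with $\ep'/\ep\in\{\frac12,2\}$, and let $0<r\leq1$. Then
\begin{equation*}
u^\ep(x,t)\leq u^{\ep'}(x,t)+C\Big(\ep+t\ep^\alpha+\frac{t\ep}{r}+tr^\beta+r^2\Big).
\end{equation*}
\end{prop}

We prove it in three steps: discretize a nearly minimizing path, rearrange its translates into chains, and splice the chains. The last step uses the following lemma, which is proved in the Appendix.

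\begin{lem}\label{splice}
Let $I$ be a compact interval and $F_1,\dots,F_m\in L^1(I;\R^D)$. There is a step function $\omega:I\to\{1,\dots,m\}$ with at most $2D^2$ jumps such that
\begin{equation*}
\int_IF_{\omega(s)}(s)\,ds=\frac1m\sum_{i=1}^m\int_IF_i(s)\,ds.
\end{equation*}
\end{lem}

\subsection{Discretization}

By continuity, we may assume that $x$ has rational coordinates and that $t>0$ is rational. Fix a tolerance $\theta\in(0,r)$, which will tend to $0$ at the end. The constants $C$ do not depend on $\theta$ or on any choice made below.

Take a nearly optimal curve in the formula \eqref{control} for $u^{\ep'}(x,t)$. Approximate its velocity in $L^1$ by a step function with rational values in $B(0,M)$ on a uniform partition, and then refine the partition. Since $L$ is uniformly continuous, we obtain a step $\sigma=t/N\leq\theta$ and a polygon $\gamma$ with the following properties. It ends at $\gamma(t)=x$, and it has rational velocity $v_k\in B(0,M)$ on $[k\sigma,(k+1)\sigma]$ for $0\leq k<N$. With
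\begin{equation*}
\gamma_k=\gamma(k\sigma),\qquad\ell_k(w)=L(w,\gamma_k/\ep',v_k),\qquad A=\sigma\sum_{k=0}^{N-1}\ell_k(\gamma_k),
\end{equation*}
it satisfies
\begin{gather}
u_0(\gamma_0)+A\leq u^{\ep'}(x,t)+\theta,\label{nearopt}\\
\big|L(w,\gamma(s)/\ep',v_k)-\ell_k(w)\big|\leq\theta\qquad\text{for }w\in\R^n,\ s\in[k\sigma,(k+1)\sigma].\label{freezey}
\end{gather}
By (R$_\beta$) there are rational vectors $g_k$ with $|g_k|\leq C$ and
\begin{equation}\label{taylor}
\ell_k(\gamma_k+h)\leq\ell_k(\gamma_k)+g_k\cdot h+C|h|^\beta+\theta|h|\qquad\text{for all }h\in\R^n.
\end{equation}
Let $Z:[0,t]\to\R^n$ be the polygon with $Z(0)=0$ and velocity $g_k$ on $[k\sigma,(k+1)\sigma]$. We work with the lifted polygon
\begin{equation*}
\Gamma(s)=\big(s,\gamma(s),Z(s)\big)\in\R\times\R^n\times\R^n,
\end{equation*}
which is $C$-Lipschitz and has rational increments $\Gamma((k+1)\sigma)-\Gamma(k\sigma)$.

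Choose $\rho>0$ so that the lattice $\Lambda=\rho\Z^{2n+1}$ contains one half of each of these increments. In particular $\rho\leq\sigma\leq r$. Put
\begin{equation*}
Q=\Lambda\cap[-r,r]^{2n+1},
\end{equation*}
and write its points as $z=(z^0,z^1,z^2)\in\R\times\R^n\times\R^n$. The set $Q$ is symmetric and has at least $r/\rho$ points on each side. Hence
\begin{equation}\label{cube}
\sum_{z\in Q}z=0,\qquad\#\{z\in Q:z+w\notin Q\}\leq C\frac{|w|}{r}|Q|\quad\text{for }w\in\Lambda.
\end{equation}

\subsection{Rearrangement into chains}

Write $\ep'/\ep=\mu/\nu$ with $\{\mu,\nu\}=\{1,2\}$. An \emph{edge} is a quadruple $e=(z,k,i,j)$ with $z\in Q$ and integers $0\leq k<N$, $0\leq i<\mu$, $0\leq j<\nu$. To it we attach a segment in $\R^{2n+1}$ and a phase in $\T^n$, namely
\begin{equation*}
\lambda\mapsto z+\Gamma\Big(\Big(k+\frac{i+\lambda}{\mu}\Big)\sigma\Big),\qquad
\lambda\mapsto\frac1{\ep'}\,\gamma\Big(\Big(k+\frac{j+\lambda}{\nu}\Big)\sigma\Big),\qquad0\leq\lambda\leq1.
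\end{equation*}
Different quadruples count as different edges even if their segments coincide. We regard the first coordinate of $\R^{2n+1}$ as time. An edge lasts for a time $\sigma/\mu$, during which its phase advances by
\begin{equation*}
\frac{\sigma v_k}{\nu\ep'}=\frac{\sigma}{\mu}\cdot\frac{v_k}{\ep}.
\end{equation*}
Thus the phase moves with velocity $v_k/\ep$, as it should along a broken $\ep$-path.

An edge is \emph{initial} if $(k,i)=(0,0)$, and \emph{final} if $(k,i)=(N-1,\mu-1)$. Given $e=(z,k,i,j)$ with $1\leq k\leq N-2$, define $(k',j')$ by $\nu k'+j'=\nu k+j+1$ and $0\leq j'<\nu$, and put
\begin{equation*}
z'=z+\Gamma\Big(\Big(k+\frac{i+1}{\mu}\Big)\sigma\Big)-\Gamma\Big(\Big(k'+\frac{i}{\mu}\Big)\sigma\Big).
\end{equation*}
If $z'\in Q$, we call $e$ \emph{good} and set $e^+=(z',k',i,j')$. Both the segment and the phase of $e^+$ then start where those of $e$ end. All other edges, including those with $k\in\{0,N-1\}$, are \emph{bad}.

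\begin{prop}\label{chains}
The edges can be partitioned into $m=\nu|Q|$ finite sequences, called chains, with the following properties.
\begin{itemize}
\item[(a)] Each chain begins with an initial edge and ends with a final edge.
\item[(b)] Within a chain, each segment starts where the preceding one ends.
\item[(c)] Each good edge $e$ is followed by $e^+$.
\end{itemize}
Moreover, there are at most $C(1+t/r)m$ bad edges.
\end{prop}

\begin{proof}
For fixed $(z,j)$, the segments of the edges $(z,k,i,j)$ form the polygon $z+\Gamma$. Consequently, at every point $P\in\R^{2n+1}$, the number of non-final edges ending at $P$ equals the number of non-initial edges starting at $P$.

A good edge $e$ is not final, and $e^+$ is not initial. The map $e\mapsto e^+$ is injective, because $(k',i,j')$ determines $(k,i,j)$ and then $z'$ determines $z$. Working at each point $P$ separately, we extend this map to a bijection $S$ from the non-final edges onto the non-initial edges such that $S(e)$ starts where $e$ ends. Time increases strictly along every edge, so $S$ has no cycles. Its orbits therefore run from an initial edge to a final edge, and these are the chains. There are $\nu|Q|$ of them, one for each initial edge.

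There are $2N$ triples $(k,i,j)$. For each of them with $1\leq k\leq N-2$, the vector $z'-z$ lies in $\Lambda$, does not depend on $z$, and has length at most $C\sigma$. By \eqref{cube}, the number of bad edges is at most $4|Q|+CN\sigma|Q|/r\leq C(1+t/r)m$.
\end{proof}

Parametrize the chain with index $\omega\in\{1,\dots,m\}$ by time, as
\begin{equation*}
s\mapsto\big(s,\xi_\omega(s),\zeta_\omega(s)\big),\qquad s\in I_\omega,
\end{equation*}
and let $y_\omega(s)$ be its phase. The endpoints of $I_\omega$ lie within $r$ of $0$ and $t$ respectively, so $I_\omega\subset I:=[-r,t+r]$. On the edge $(z,k,i,j)$ we have
\begin{equation}\label{onedge}
\xi_\omega(s)=z^1+\gamma(s-z^0),\quad\zeta_\omega(s)=z^2+Z(s-z^0),\quad\dot\xi_\omega=v_k,\quad\dot\zeta_\omega=g_k.
\end{equation}
The pair $(\xi_\omega,y_\omega)$ is a broken $\ep$-path whose breaks occur only at the ends of bad edges.

Extend $\gamma$, $Z$, $\xi_\omega$ and $\zeta_\omega$ continuously to $I$ by constants on either side of their domains. Every point of $I$ is within $2r$ of $I_\omega$, so \eqref{onedge} gives
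\begin{equation}\label{tube}
|\xi_\omega-\gamma|+|\zeta_\omega-Z|\leq Cr\qquad\text{on }I.
\end{equation}
We define two more functions on $I$, both equal to zero outside $I_\omega$. On the edge $e=(z,k,i,j)$ of the chain, set
\begin{equation*}
c_\omega=\ell_k(\gamma_k)+g_k\cdot z^1,\qquad b_\omega=\begin{cases}\mu/\sigma&\text{if $e$ is bad},\\0&\text{if $e$ is good}.\end{cases}
\end{equation*}
Collect these data in the vector
\begin{equation*}
F_\omega=\Big(\mathbf{1}_{I_\omega},\ \dot\xi_\omega,\ c_\omega,\ \frac{d}{ds}(\xi_\omega\cdot Z),\ b_\omega\Big)\in L^1(I;\R^{n+4}).
\end{equation*}

\begin{prop}\label{average}
There is $B\leq C(1+t/r)$ such that
\begin{equation}\label{mean}
\frac1m\sum_{\omega=1}^m\int_IF_\omega\,ds=\big(t,\ x-\gamma_0,\ A,\ x\cdot Z(t),\ B\big).
\end{equation}
\end{prop}

\begin{proof}
Every edge lies in exactly one chain and lasts for a time $\sigma/\mu$. For fixed $(z,k)$ there are $\mu\nu$ edges, with total duration $\nu\sigma$. Summing over $(z,k)$ and using $\sum_{z\in Q}z^1=0$ gives the first three components.

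The fourth component of $\int_IF_\omega$ is $\xi_\omega(t+r)\cdot Z(t)$, because $Z(-r)=0$. The points $\xi_\omega(t+r)$ are the points $x+z^1$, with each $z\in Q$ occurring $\nu$ times, so their average is $x$. Finally, $\int_Ib_\omega$ is the number of bad edges in the chain, and Proposition \ref{chains} bounds its average.
\end{proof}

\subsection{Splicing the chains}

\begin{proof}[Proof of Proposition \ref{propnd}]
Apply Lemma \ref{splice} to the functions $F_\omega$. We obtain a partition of $I$ into consecutive intervals $J_1,\dots,J_q$, with $q\leq2(n+4)^2+1$, and indices $\omega_1,\dots,\omega_q$ such that
\begin{equation}\label{matched}
\sum_{l=1}^q\int_{J_l}F_{\omega_l}\,ds=\big(t,\ x-\gamma_0,\ A,\ x\cdot Z(t),\ B\big).
\end{equation}
Let $X$ be the Lipschitz curve on $I$ with $X(-r)=\gamma_0$ and $\dot X=\dot\xi_{\omega_l}$ on $J_l$. By the second component of \eqref{matched}, $X(t+r)=x$. On $J_l$ we have $X=\xi_{\omega_l}+h_l$ for a constant vector $h_l$. By \eqref{tube}, $|h_1|\leq Cr$ and $|h_{l+1}-h_l|\leq Cr$. Since $q$ depends only on $n$, it follows that
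\begin{equation}\label{hl}
|h_l|\leq Cr\qquad\text{for all }l.
\end{equation}

The curve $X$ is locally constant outside the intervals $J_l'=J_l\cap I_{\omega_l}$. Their lengths add up to $t$, by the first component of \eqref{matched}. Concatenating the pieces $(X,y_{\omega_l})|_{J_l'}$ in order therefore gives a broken $\ep$-path $(\xi,y)$ on $[0,t]$ from $\gamma_0$ to $x$.

Every break in the interior of $J'_l$ is the end of a bad edge, and all but at most one of those edges lie entirely in $J'_l$. So there are at most $1+\int_{J_l}b_{\omega_l}$ such breaks. Counting the junctions as well, $(\xi,y)$ has at most
\begin{equation}\label{breaks}
B+2q\leq C(1+t/r)
\end{equation}
breaks.

It remains to estimate the action. Suppose that $s\in J_l'$ lies in the edge $(z,k,i,j)$ of the chain $\omega_l$. By \eqref{onedge} and \eqref{hl},
\begin{equation*}
|X(s)-\gamma_k-z^1-h_l|\leq M\sigma,\qquad|X(s)-\gamma_k|\leq Cr.
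\end{equation*}
Using \eqref{freezey}, \eqref{taylor} and $\sigma\leq\theta$, we find
\begin{equation*}
L(X,y_{\omega_l},\dot X)\leq\ell_k(\gamma_k)+g_k\cdot(z^1+h_l)+C(r^\beta+\theta)=c_{\omega_l}+h_l\cdot\dot\zeta_{\omega_l}+C(r^\beta+\theta).
\end{equation*}
Both $c_{\omega_l}$ and $\dot\zeta_{\omega_l}$ vanish on $J_l\setminus J_l'$. The third component of \eqref{matched} thus gives
\begin{equation}\label{action}
\int_0^tL(\xi,y,\dot\xi)\,ds\leq A+\sum_{l=1}^q\int_{J_l}h_l\cdot\dot\zeta_{\omega_l}\,ds+Ct(r^\beta+\theta).
\end{equation}
By the fourth component of \eqref{matched},
\begin{equation*}
\sum_{l=1}^q\int_{J_l}h_l\cdot\dot Z\,ds=\int_I\frac{d}{ds}(X\cdot Z)\,ds-\sum_{l=1}^q\int_{J_l}\frac{d}{ds}(\xi_{\omega_l}\cdot Z)\,ds=x\cdot Z(t)-x\cdot Z(t)=0.
\end{equation*}
Hence, by \eqref{tube} and \eqref{hl},
\begin{equation}\label{cross}
\sum_{l=1}^q\int_{J_l}h_l\cdot\dot\zeta_{\omega_l}\,ds=\sum_{l=1}^qh_l\cdot\int_{J_l}\frac{d}{ds}(\zeta_{\omega_l}-Z)\,ds\leq Cr^2.
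\end{equation}
Combining Lemma \ref{broken} with \eqref{nearopt} and \eqref{breaks}--\eqref{cross}, we obtain
\begin{equation*}
u^\ep(x,t)\leq u^{\ep'}(x,t)+\theta+Ct(r^\beta+\theta)+Cr^2+C\Big(1+\frac tr\Big)\ep+Ct\ep^\alpha.
\end{equation*}
Letting $\theta\to0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
For $t>0$, take $r=\min\{\ep^{1/(1+\beta)},(t\ep)^{1/3}\}$ in Proposition \ref{propnd}. Then
\begin{equation*}
tr^\beta\leq t\ep^{\frac\beta{1+\beta}},\qquad r^2\leq(t\ep)^{2/3},\qquad\frac{t\ep}{r}\leq t\ep^{\frac\beta{1+\beta}}+(t\ep)^{2/3},
\end{equation*}
and $\alpha\geq\beta/(1+\beta)$. Applying this in both directions gives
\begin{equation*}
|u^\ep(x,t)-u^{\ep/2}(x,t)|\leq C\Big(\ep+(t\ep)^{2/3}+t\ep^{\frac\beta{1+\beta}}\Big).
\end{equation*}
The first inequality in \eqref{rate2} now follows from \eqref{telescope}. The second holds because $\beta/(1+\beta)\leq2/3$.
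\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In case (a) take $g=0$, and in case (b) take $g=-D_xV(x,y)$. In case (c), fix $R$, let $p_0$ attain the maximum that defines $L_R(x,y,v)$, and put $g=-D_xH(x,y,p_0)$. There are $c,K>0$, depending only on $H$ and $R$, such that for $|p|\leq R$
\begin{align*}
p\cdot v-H(x,y,p)&\leq L_R(x,y,v)-c|p-p_0|^2,\\
H(x,y,p)-H(x+h,y,p)&\leq g\cdot h+K|p-p_0||h|+K|h|^\beta.
\end{align*}
Adding these and maximizing over $p$ yields
\begin{equation*}
L_R(x+h,y,v)\leq L_R(x,y,v)+g\cdot h+K|h|^\beta+\frac{K^2}{4c}|h|^2.
\end{equation*}
This gives (R$_\beta$) for $|h|\leq1$. For $|h|\geq1$ it follows from the boundedness of $D_xH$.
\end{proof}

\section{Optimality of the rates}

In each example there are two cheap lanes in the fast variable, with different velocities. The effective problem can mix them at no cost. A path for \eqref{Ce} must either switch lanes often or stray from the set where the slow cost is smallest. The following lemma bounds $u$ from above.

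\begin{lem}\label{lanes}
Assume $\mathrm{(H1)}$--$\mathrm{(H3)}$ and \eqref{holder} for some exponent $\alpha\in(0,1]$. Let $v^\pm\in\R^n$, $y^\pm\in\T^n$ and $E\in\R$ satisfy
\begin{equation*}
p\cdot v^\pm-H(0,y^\pm+sv^\pm,p)\leq E\qquad\text{for all }p\in\R^n,\ s\in\R.
\end{equation*}
Put $\bar v=(v^++v^-)/2$, and suppose that $H(s\bar v,y,p)=H(0,y,p)$ for all $s,y,p$. Then $u(0,t)\leq u_0(-t\bar v)+Et$.
\end{lem}

\begin{proof}
We may take $M\geq|v^\pm|$. Divide $[0,t]$ into $2N$ equal intervals. Let $\xi$ start at $-t\bar v$ and move with the velocities $v^+$ and $v^-$ alternately on these intervals, and let the phase be $y^\pm+sv^\pm/\ep$ accordingly. This is a broken $\ep$-path that ends at $0$ and stays within $Ct/N$ of $\R\bar v$. By Lemma \ref{broken} and \eqref{Lholder},
\begin{equation*}
u^\ep(0,t)\leq u_0(-t\bar v)+Et+Ct(t/N)^\alpha+CN\ep+Ct\ep^\alpha.
\end{equation*}
Let $\ep\to0$ and then $N\to\infty$.
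\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
We bound $u^\ep$ from below by smooth subsolutions. Let $e_1,\dots,e_n$ be the standard basis and write $\psi=\tanh$. We use the facts
\begin{equation}\label{tanh}
0<\psi'\leq1,\qquad\psi'\geq\tfrac25\ \text{ on }[-1,1],\qquad\psi(\delta)\geq\delta/2\ \text{ for }0\leq\delta\leq1.
\end{equation}
In (i) and (iii) we abbreviate $\cc=\cos(2\pi x_2/\ep)$ and $\sn=\sin(2\pi x_2/\ep)$. In both of these cases Lemma \ref{lanes} applies with $v^\pm=\pm e_1$, $y^+=0$, $y^-=e_2/2$ and $E=0$; note that $G\geq0$. It gives $u(0,t)\leq0$.

\medskip
\noindent\emph{Case} (i). Put $\delta=\ep^{1/(1+\beta)}$, so that $\ep/\delta=\delta^\beta$. With $\tau=1/10$ and $\lambda=\tau\delta^\beta/5$, define
\begin{equation*}
\varphi(x,t)=\lambda t-\tau\ep\,\psi(x_1/\delta)\,\cc-\tau\ep.
\end{equation*}
Then $\varphi(\cdot,0)\leq0$. Let $\eta=\tau\delta^\beta\psi'(x_1/\delta)\in(0,\tau]$. We have $\varphi_{x_1}=-\eta\cc$ and $|\varphi_{x_2}|\leq2\pi\tau|\sn|$. Since $2\pi^2\tau^2\leq1/4$,
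\begin{align*}
H(x,x/\ep,D\varphi)&\leq\big(\tfrac12\eta^2-\eta\big)\cc^2-\tfrac14\sn^2-|\psi(x_1)|^\beta\\
&\leq-\tfrac12\eta-|\psi(x_1)|^\beta.
\end{align*}
By \eqref{tanh}, $\eta/2\geq\lambda$ if $|x_1|\leq\delta$, and $|\psi(x_1)|^\beta\geq\delta^\beta/4\geq\lambda$ otherwise. So $\varphi$ is a subsolution of \eqref{Ce}, and $u^\ep(0,t)\geq\lambda t-\tau\ep$ by comparison.

\medskip
\noindent\emph{Case} (ii). Let $y^+=0$, $y^-=e_3/2$, $v^+=2e_1$ and $v^-=2e_2$. The circles $y^\pm+\R v^\pm$ in $\T^n$ are contained in the open sets
\begin{align*}
U^+&=\big\{y:\operatorname{dist}(y_2,\Z)<\tfrac18,\ \operatorname{dist}(y_3,\Z)<\tfrac18\big\},\\
U^-&=\big\{y:\operatorname{dist}(y_1,\Z)<\tfrac18,\ \operatorname{dist}(y_3-\tfrac12,\Z)<\tfrac18\big\},
\end{align*}
whose closures are disjoint. Let $P=2e_1+2e_2$ and $u_0(x)=P\cdot x$. The coordinate $y_2$ is single-valued near $\overline{U^+}$, and $y_1$ is single-valued near $\overline{U^-}$. Using cutoff functions, we can therefore find $\chi\in\mathrm{C}^\infty(\T^n)$ such that $q=P+D\chi$ equals $v^\pm$ on $U^\pm$ and vanishes at some point outside $U^+\cup U^-$.

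Choose $W\in\mathrm{C}^\infty(\T^n;[0,1])$ equal to $0$ on the two circles and to $1$ outside $U^+\cup U^-$. With $e=(e_1-e_2)/2$, define
\begin{equation*}
a(x)=1+\psi(e\cdot x)^2,\qquad b(y)=1-W(y)-\tfrac12|q(y)|^2.
\end{equation*}
Then $b=-1-W$ on $U^\pm$ and $b=-\frac12|q|^2$ elsewhere, so $\max b=0$. On the two circles, $H(0,y,p)=\frac12|p|^2-1$. Lemma \ref{lanes} applies with $E=3$ and $\bar v=e_1+e_2$, and gives $u(0,t)\leq-4t+3t=-t$.

Let $w=e\cdot q$, which equals $\pm1$ on $U^\pm$. Put $\delta=\ep^{1/3}$ and $\lambda=\tau\delta^2/5$, where $\tau\in(0,1)$ is a small constant. Define
\begin{equation*}
\varphi(x,t)=P\cdot x+(\lambda-1)t+\ep\chi(x/\ep)-\tau\ep\,\psi(e\cdot x/\delta)\,w(x/\ep)-C_1\ep,
\end{equation*}
with $C_1=\|\chi\|_{L^\infty}+\|w\|_{L^\infty}$, so that $\varphi(\cdot,0)\leq u_0$. Then $D\varphi=q+\tilde q$, where
\begin{equation*}
\tilde q=-\eta we-\tau\psi(e\cdot x/\delta)Dw,\qquad\eta=\tau\delta^2\psi'(e\cdot x/\delta),
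\end{equation*}
and periodic functions are evaluated at $x/\ep$. By the definition of $b$,
\begin{equation*}
\varphi_t+H(x,x/\ep,D\varphi)=\lambda-W+\psi(e\cdot x)^2b+q\cdot\tilde q+\tfrac12|\tilde q|^2.
\end{equation*}
If $x/\ep\notin U^+\cup U^-$, the right side is at most $\lambda-1+C\tau$, which is negative for small $\tau$. If $x/\ep\in U^\pm$, then $Dw=0$, $q\cdot\tilde q=-\eta$, $|\tilde q|^2=\eta^2/2$ and $b\leq-1$. The right side is then at most $\lambda-\psi(e\cdot x)^2-\eta/2$, which is nonpositive by \eqref{tanh}, as in case (i). Hence $u^\ep(0,t)\geq-t+\lambda t-C\ep$.

\medskip
\noindent\emph{Case} (iii). Put $\delta=\sqrt\ep$, $\tau=1/120$ and $\lambda=\tau\delta/5$, and define
\begin{equation*}
\varphi(x,t)=\lambda t-\tau\ep\,\psi(x_1/\delta)\,\cc\,(2+\sn)-3\tau\ep.
\end{equation*}
Then $\varphi(\cdot,0)\leq0$. With $\eta=\tau\delta\psi'(x_1/\delta)$,
\begin{equation*}
\varphi_{x_1}=-\eta(2+\sn)\cc,\qquad\varphi_{x_2}=-2\pi\tau\psi(x_1/\delta)(1-2\sn-2\sn^2).
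\end{equation*}
Since $|\varphi_{x_2}|\leq6\pi\tau<1$, we have $G(\varphi_{x_2})=0$. Since $\eta\leq\eta(2+\sn)\leq1$, we have $\frac12\varphi_{x_1}^2+\varphi_{x_1}\cc\leq-\frac12\eta\cc^2$. Let $f=\psi(x_1/\delta)\psi(x_1)\in[0,1]$. From $1-2\sn-2\sn^2\geq\frac12-4\sn^2$ and $8\pi\tau\leq\frac14$ we get
\begin{equation*}
\varphi_{x_2}\tanh x_1\leq-\pi\tau f+\tfrac14\sn^2.
\end{equation*}
Altogether,
\begin{equation*}
H(x,x/\ep,D\varphi)\leq-\tfrac12\eta\cc^2-\tfrac14\sn^2-\pi\tau f\leq-\tfrac12\eta-\pi\tau f.
\end{equation*}
By \eqref{tanh}, $\eta/2\geq\lambda$ if $|x_1|\leq\delta$, and $\pi\tau f\geq\pi\tau\delta/4\geq\lambda$ otherwise. Thus $\varphi$ is a subsolution, and $u^\ep(0,t)\geq\lambda t-3\tau\ep$.
\end{proof}

\begin{rem}\label{rem1d}
Both terms in Theorem \ref{thm1} are needed. For the term $\ep$, see \cite[Proposition 4.3]{MTY}. For the term $t\ep^\beta$ we use an example of the kind considered in \cite[Section 4]{HJ}. Take $u_0=0$ and $H=\frac12p^2-|\tanh x|^\beta-\cos^2(\pi y)$. Considering $|x|\leq\ep/4$ and $|x|\geq\ep/4$ separately shows that $H(x,x/\ep,0)\leq-\ep^\beta/8$. Hence $u^\ep\geq t\ep^\beta/8$. On the other hand, Lemma \ref{lanes} with $v^\pm=0$, $y^\pm=1/2$ and $E=0$ gives $u(0,t)\leq0$.
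\end{rem}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{broken}]
Split $[0,t]$ at the breaks. On each of the at most $J+1$ resulting intervals $[s_1,s_2]$ there is $w\in[0,1)^n$ with $y=\xi/\ep+w$ in $\T^n$. The curve $\gamma=\xi+\ep w$ satisfies $\gamma/\ep=y$, $\dot\gamma=\dot\xi$ and $|\gamma-\xi|\leq\sqrt n\,\ep$. By \eqref{dpp}, \eqref{Lholder} and the Lipschitz bound on $u^\ep$,
\begin{equation*}
u^\ep(\xi(s_2),s_2)-u^\ep(\xi(s_1),s_1)\leq\int_{s_1}^{s_2}L(\xi,y,\dot\xi)\,ds+C(s_2-s_1)\ep^\alpha+2R_0\sqrt n\,\ep.
\end{equation*}
Summing over the intervals gives the claim.
\end{proof}

\begin{proof}[Proof of Lemma \ref{splice}]
Identify the endpoints of $I$ to form a circle. We first show that for $F\in L^1(I;\R^D)$ and $\lambda\in[0,1]$ there is a union $E$ of at most $D$ arcs with
\begin{equation}\label{SWeq}
\int_EF\,ds=\lambda\int_IF\,ds.
\end{equation}
This is a version of the theorem of Stromquist and Woodall \cite{SW}, and we include the short argument for completeness.

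Let $\mathcal{A}$ be the set of $\lambda$ for which such an $E$ exists. It contains $0$ and $1$. It is closed, by compactness of the set of endpoints. Taking complements shows that it is invariant under $\lambda\mapsto1-\lambda$.

It is also invariant under $\lambda\mapsto\lambda/2$. To see this, take $E$ as in \eqref{SWeq}, with disjoint arcs, and lay the arcs end to end. For $w=(w_0,\dots,w_D)$ in the unit sphere $\mathbb{S}^D$, cut the resulting interval into consecutive parts $E_0,\dots,E_D$ of lengths $w_i^2|E|$. The map
\begin{equation*}
w\mapsto\sum_{i=0}^D\operatorname{sgn}(w_i)\int_{E_i}F\,ds
\end{equation*}
from $\mathbb{S}^D$ to $\R^D$ is continuous and odd, so it has a zero by the Borsuk--Ulam theorem. At this zero, the $D$ cuts divide $E$ into at most $2D$ arcs, and the signs sort these arcs into two families with the same integral of $F$. One family has at most $D$ arcs, so $\lambda/2\in\mathcal{A}$. It follows that $\mathcal{A}$ contains all dyadic rationals in $[0,1]$, and hence $\mathcal{A}=[0,1]$.

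Now let $F',F''\in L^1(I;\R^D)$ and apply \eqref{SWeq} to $F=F'-F''$. The function equal to $F'$ on $E$ and to $F''$ elsewhere has integral $\lambda\int_IF'+(1-\lambda)\int_IF''$, and it switches between $F'$ and $F''$ at most $2D$ times. By Carath\'eodory's theorem, $\frac1m\sum_i\int_IF_i$ is a convex combination of at most $D+1$ of the vectors $\int_IF_i$. We realize this combination by applying the preceding construction at most $D$ times, bringing in one new $F_i$ each time. The total number of jumps is at most $2D^2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bardi} M. Bardi and I. Capuzzo-Dolcetta, \emph{Optimal Control and Viscosity Solutions of Hamilton--Jacobi--Bellman Equations}, Birkh\"auser, Boston, 1997.

\bibitem{Burago} D. Burago, Periodic metrics, \emph{Adv. Soviet Math.} 9 (1992), 205--210.

\bibitem{CDI} I. Capuzzo-Dolcetta and H. Ishii, On the rate of convergence in homogenization of Hamilton--Jacobi equations, \emph{Indiana Univ. Math. J.} 50 (2001), 1113--1129.

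\bibitem{Coop1} W. Cooperman, A near-optimal rate of periodic homogenization for convex Hamilton--Jacobi equations, \emph{Arch. Ration. Mech. Anal.} 245 (2022), 809--817.

\bibitem{Coop2} W. Cooperman, Slow periodic homogenization for Hamilton--Jacobi equations, arXiv:2302.01879.

\bibitem{DEHZ} Z. Ding, I. Ekren, Y. Han and A. Zitridis, Quantitative homogenization of convex Hamilton--Jacobi equations in the Wasserstein space, arXiv:2606.22103.

\bibitem{Evans} L. C. Evans, Periodic homogenisation of certain fully nonlinear partial differential equations, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 120 (1992), 245--265.

\bibitem{HJ} Y. Han and J. Jang, Rate of convergence in periodic homogenization for convex Hamilton--Jacobi equations with multiscales, \emph{Nonlinearity} 36 (2023), 5279--5297; arXiv:2303.05738.

\bibitem{Hedlund} G. A. Hedlund, Geodesics on a two-dimensional Riemannian manifold with periodic coefficients, \emph{Ann. of Math.} 33 (1932), 719--739.

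\bibitem{LPV} P.-L. Lions, G. Papanicolaou and S. R. S. Varadhan, Homogenization of Hamilton--Jacobi equations, unpublished manuscript, 1987.

\bibitem{LTY} Z. Liu, H. V. Tran and Y. Yu, Sharp global and almost everywhere convergence rates for periodic homogenization of viscous quadratic Hamilton--Jacobi equations, arXiv:2604.19948.

\bibitem{MTY} H. Mitake, H. V. Tran and Y. Yu, Rate of convergence in periodic homogenization of Hamilton--Jacobi equations: the convex setting, \emph{Arch. Ration. Mech. Anal.} 233 (2019), 901--934.

\bibitem{Nguyen} H. Nguyen-Tien, Optimal convergence rate for homogenization of convex Hamilton--Jacobi equations in the periodic spatial-temporal environment, arXiv:2212.14782.

\bibitem{SY} T. Sato and J. Ye, Quantitative homogenization for obstacle problems of convex Hamilton--Jacobi equations, arXiv:2608.23951.

\bibitem{SW} W. Stromquist and D. R. Woodall, Sets on which several measures agree, \emph{J. Math. Anal. Appl.} 108 (1985), 241--248.

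\bibitem{Tran} H. V. Tran, \emph{Hamilton--Jacobi Equations: Theory and Applications}, Graduate Studies in Mathematics 213, Amer. Math. Soc., 2021.

\bibitem{TY} H. V. Tran and Y. Yu, Optimal convergence rate for periodic homogenization of convex Hamilton--Jacobi equations, \emph{Indiana Univ. Math. J.} 74 (2025).

\bibitem{Tu} S. N. T. Tu, Rate of convergence for periodic homogenization of convex Hamilton--Jacobi equations in one dimension, \emph{Asymptot. Anal.} 121 (2021), 171--194; arXiv:1808.06129.

\bibitem{ZB} M. I. Zelikin and V. F. Borisov, \emph{Theory of Chattering Control}, Birkh\"auser, Boston, 1994.

\end{thebibliography}

\end{document}
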